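\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mythm}{Theorem}
\newtheorem{mylem}{Lemma}
\newtheorem{mydef}{Definition}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\nd{\mathrm{nd}}
\def\dbar{{\overline{\partial}}}
\title{Short proofs of two vanishing theorems\\ for pseudoeffective line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give short proofs of two Kawamata-Viehweg type theorems of X.~Wu on compact K\"ahler manifolds. In the third section, the theorem involving multiplier ideals is proved without strong openness and without Skoda's integrability theorem. In the fourth, the theorem on line bundles that are nef in codimension one is deduced from Hodge theory, with no $L^2$ estimate. The last section, which these proofs do not use, extends the second theorem to arbitrary codimension.
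\end{abstract}

\section{Introduction}

By Kodaira's theorem, the higher cohomology of $K_X\otimes L$ vanishes when $L$ is a positive line bundle. If $L$ is only nef and $X$ is projective of dimension $n$, the Kawamata-Viehweg theorem still gives vanishing in degrees above $n-\nd(L)$, where $\nd(L)$ is the numerical dimension. Its proof uses hyperplane sections, which a compact K\"ahler manifold may not have.

Demailly and Peternell \cite{DP03} used Monge-Amp\`ere equations instead, and Cao \cite{Cao14} extended their method to pseudoeffective (psef) line bundles. Wu \cite{Wu} obtained two further theorems in this direction. One of them involves the following notion, based on Boucksom's minimal multiplicities \cite{Bou04}.

\paragraph{Definition A.}
A psef line bundle $L$ is \emph{nef in codimension $k$} if its generic minimal multiplicity $\nu(L,Z)$ is zero for each irreducible analytic set $Z$ of codimension $\le k$.

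\medskip
The purpose of this note is to simplify the proofs of both theorems. In all statements, $X$ is a compact K\"ahler manifold of dimension $n$. Section 3 treats the first one.

\paragraph{Theorem A (Wu).}
\emph{Let $h$ be a singular metric with positive curvature current on a line bundle $L$ over $X$. For $q\ge n-\nd(L)+1$, the natural map
$$H^q(X,K_X\otimes L\otimes\cI(h))\longrightarrow H^q(X,K_X\otimes L)$$
is zero.}

\medskip
The proof in \cite{Wu} relies on the strong openness theorem of Guan and Zhou \cite{GZ15} and on a uniform version of Skoda's integrability theorem. So do the proofs of the related results in \cite{Dem14} and in the recent paper \cite{MQZ26}. Both tools are there to control a linear combination of the weight $\varphi$ of $h$ and a Monge-Amp\`ere potential $\psi$. We use $\log(e^\varphi+e^\psi)$ instead. This weight is at least $\varphi$, so no integrability question arises.

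Section 4 treats the second theorem.

\paragraph{Theorem B (Wu).}
\emph{Let $L$ be a line bundle on $X$ that is nef in codimension $1$, with $\langle L^2\rangle\ne0$. Suppose that $c_1(L)=c_1(D)$ for an effective integral divisor $D$. Then $H^q(X,K_X\otimes L)=0$ for $q\ge n-1$.}

\medskip
Following \cite{DP03}, Wu derives this from Theorem A, duality on the non-reduced divisor $D$, and a study of the Albanese map. Our proof needs none of these. It adapts Ramanujam's argument for projective surfaces \cite{Ram72} (see also \cite{Reid}), and consists of three applications of the Hodge index theorem.

Finally, in Section 5 we iterate the estimate of Section 3 and obtain a stronger statement.

\paragraph{Theorem C.}
\emph{Let $L$ be a line bundle on $X$ that is nef in codimension $p-1$, with $\langle L^p\rangle\ne0$. Then $H^q(X,K_X\otimes L)=0$ for $q\ge n-p+1$.}

\medskip
For projective $X$ this is proved in \cite{Wu}. We have not found the K\"ahler case in the literature. For $p=2$ it removes the divisor $D$ from Theorem B, and for nef $L$ it is the vanishing expected in the introduction of \cite{DP03}.

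\section{Nefness in higher codimension and numerical dimension}

We assume $X$ connected, and fix a K\"ahler form $\omega$ and a smooth metric $h_\infty$ on the psef line bundle $L$. Let $\theta$ be the Chern form of $h_\infty$, and put $\theta_\delta=\theta+\delta\omega$ and $dd^c=\frac{i}{2\pi}\partial\dbar$. Pointwise norms refer to $\omega$ and $h_\infty$, and
$$\|f\|_\Phi^2=\int_X|f|^2e^{-\Phi}\,dV_\omega .$$
The eigenvalues of a real $(1,1)$-form $S$ with respect to $\omega$ are written $\lambda_1(S)\le\dots\le\lambda_n(S)$.

A quasi-psh function has \emph{analytic singularities} if locally it is $c\log\sum|g_j|^2$ plus a bounded term, with $c>0$ and $g_j$ holomorphic. As in \cite{Wu}, the bounded term is understood to be smooth off the poles and to become smooth on a log resolution. So if a positive current $T$ has such potentials, Hironaka's theorem gives a composition $\mu:Y\to X$ of blow-ups with smooth centres such that
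\begin{equation}\label{res}
\mu^*T=\beta+[E],
\end{equation}
where $\beta\ge0$ is a smooth closed form and $E$ is an effective $\R$-divisor.

\begin{mydef}
We write $\langle L^p\rangle\ne0$ if there is $c>0$ such that, for every $\varepsilon>0$, the class $\{\theta_\varepsilon\}$ contains a positive current $T$ with analytic singularities for which
$$\int_Y\beta^p\wedge\mu^*\omega^{n-p}\ge c .$$
The largest such $p$ is $\nd(L)$.
\end{mydef}

The integral is the mass of $T^p\wedge\omega^{n-p}$ outside the poles. The positive product of \cite{BDPP} is defined with $p$ currents rather than one; taking their mean shows that the condition is the same.

We will use Demailly's regularisation theorem \cite{Dem92} (see also \cite[Theorem 3.2]{DPa04}).

\begin{mythm}\label{reg}
Let $\varepsilon\ge0$, and let $\varphi$ be quasi-psh with $\theta_\varepsilon+dd^c\varphi\ge0$. Then $\varphi$ is the decreasing limit of functions $\varphi_k$ with analytic singularities such that $\theta_{\varepsilon+\varepsilon_k}+dd^c\varphi_k\ge0$, where $\varepsilon_k\to0$.
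\end{mythm}

Let $T_{\min,\varepsilon}$ be a positive current with minimal singularities in $\{\theta_\varepsilon\}$. The number in Definition A is given in terms of Lelong numbers by
$$\nu(L,Z)=\inf_{x\in Z}\,\sup_{\varepsilon>0}\,\nu(T_{\min,\varepsilon},x).$$

\begin{mylem}\label{chi}
Let $L$ be nef in codimension $k$ and let $\delta>0$. There is a function $\chi$ with analytic singularities, whose poles have codimension $>k$, such that $\theta_\delta+dd^c\chi\ge0$.
\end{mylem}

\begin{proof}
Obtain $\chi$ by regularising a potential of $T_{\min,\delta/2}$. The Lelong numbers of $\chi$ at its poles have a positive lower bound, and they do not exceed those of $T_{\min,\delta/2}$. Hence $\nu(L,Z)>0$ for every component $Z$ of the set of poles.
\end{proof}

\section{Wu's form of Cao's vanishing theorem}

The general plan is that of \cite{DP03,Cao14,Wu}: solve a Monge-Amp\`ere equation, solve $\dbar$ up to an error, and show that the error tends to zero. The first lemma is a known construction (compare \cite{Bou02,Cao14}), and the second is a variant of the Bochner estimate with error term in \cite{DP03}. We prove both. The eigenvalue estimate goes back to Mourougane \cite{Mou}. What changes is the choice of weight, for which we borrow a familiar gluing device of pluripotential theory.

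\begin{mylem}\label{vol}
Assume $\langle L^p\rangle\ne0$. There is $a>0$ with the following property. For each $\delta\in(0,1]$ there is a quasi-psh function $\psi$, smooth outside a proper analytic set $Z$, such that
$$\sup_X\psi=0,\qquad R:=\theta_\delta+dd^c\psi\ge0,\qquad R^n\ge a\,\delta^{n-p}\omega^n\ \text{ on }X\setminus Z.$$
\end{mylem}

\begin{proof}
Take $c$ and $T\in\{\theta_{\delta/2}\}$ as in Definition 1, with the resolution \eqref{res}. There is an effective exceptional $\R$-divisor $F$ such that $\mu^*\{\omega\}-t\{F\}$ is K\"ahler for $0<t\le1$. The class $\{\beta\}+\frac\delta2(\mu^*\{\omega\}-t\{F\})$ is then K\"ahler. As $t\to0$, its volume tends to
$$\int_Y\Big(\beta+\frac\delta2\mu^*\omega\Big)^n\ge c\,(\delta/2)^{n-p}.$$
Put $a=2^{-n-1}c/\int_X\omega^n$. For small $t$ we have found a K\"ahler form $\kappa$ and an effective $\R$-divisor $G$ on $Y$ with
\begin{equation}\label{model}
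\mu^*\{\theta_\delta\}=\{\kappa\}+\{G\},\qquad V:=\int_Y\kappa^n>a\,\delta^{n-p}\int_X\omega^n .
\end{equation}
By Yau's theorem \cite{Yau78}, we may choose $\kappa$ in its class so that $\kappa^n$ is any given smooth positive volume form of mass $V$. Choose one that dominates $a\,\delta^{n-p}\mu^*\omega^n$. Then $R=\mu_*(\kappa+[G])$ and its normalised potential $\psi$ have the required properties.
\end{proof}

\begin{mylem}\label{boch}
Let $U$ be the complement of a proper analytic subset of $X$. Let $\Phi\in C^\infty(U)$ be bounded above, with $S:=\theta_\delta+dd^c\Phi\ge0$ for some $\delta>0$. Let $f$ be a $\dbar$-closed $L$-valued $(n,q)$-form with $q\ge1$ and $\|f\|_\Phi<\infty$. Then $f=\dbar v+w$ on $X$, where $v$ and $w$ are $L^2$ forms and
$$\|w\|_\Phi\le\|f\|_\Phi,\qquad \int_U\lambda_q(S)\,|w|^2e^{-\Phi}dV_\omega\le q\delta\,\|f\|_\Phi^2 .$$
\end{mylem}

\begin{proof}
The set $U$ has a complete K\"ahler metric $\omega'$ \cite[Th\'eor\`eme 1.5]{Dem82}. Let $\|\cdot\|_k$ be the $L^2$ norm given by $\omega_k=\omega+\omega'/k$ and $h_\infty e^{-\Phi}$. Since $f$ has type $(n,q)$ and $\omega_k\ge\omega$, we have $\|f\|_k\le\|f\|_\Phi$.

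The operator $\dbar$ is closed, so $\|f-\dbar v\|_k^2+\delta\|v\|_k^2$ has a minimiser $v_k$ in its domain. Put $w_k=f-\dbar v_k$. Comparison with $v=0$ and the Euler equation give
$$\|w_k\|_k^2+\delta\|v_k\|_k^2\le\|f\|_\Phi^2,\qquad \dbar w_k=0,\qquad\dbar^*w_k=\delta v_k .$$
The curvature of $h_\infty e^{-\Phi}$ is at least $S-\delta\omega_k$. Let $\lambda_{q,k}$ be the $q$-th eigenvalue of $S$ with respect to $\omega_k$. As $\omega_k$ is complete, the Bochner-Kodaira-Nakano inequality applies to $w_k$ and yields
$$\big\|\lambda_{q,k}^{1/2}\,w_k\big\|_k^2\le\frac1{2\pi}\|\dbar^*w_k\|_k^2+q\delta\|w_k\|_k^2\le q\delta\,\|f\|_\Phi^2 .$$
On compact subsets of $U$, $\omega_k\to\omega$ uniformly. A subsequence of $(v_k,w_k)$ therefore converges weakly in $L^2_{\rm loc}(U)$ to a pair $(v,w)$ satisfying the stated bounds, with $\|v\|_\Phi<\infty$. Since $\Phi$ is bounded above, $v$ and $w$ are $L^2$ on $X$. Finally, a $\dbar$-equation between $L^2$ forms extends across an analytic set \cite[Lemme 6.9]{Dem82}.
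\end{proof}

\begin{proof}[Proof of Theorem A]
Write $h=h_\infty e^{-\varphi}$. Apply a partition of unity to a \v Cech cocycle with values in $K_X\otimes L\otimes\cI(h)$. The image of its class is then represented by a smooth $\dbar$-closed $(n,q)$-form $f$ with $\|f\|_\varphi<\infty$. By Serre duality, we must show that $\int_Xf\wedge u=0$ for every smooth $\dbar$-closed $(0,n-q)$-form $u$ with values in $L^{-1}$. Below, all constants are independent of $\delta\in(0,1]$.

After we subtract a constant from $\varphi$, Theorem \ref{reg} gives functions $\varphi_\delta$ with analytic singularities such that $\varphi\le\varphi_\delta\le0$ and $\theta_\delta+dd^c\varphi_\delta\ge0$. Take $\psi$ and $R$ from Lemma \ref{vol} with $p=\nd(L)$, and write $\lambda_j=\lambda_j(R)$. On the set $U$ where $\varphi_\delta$ and $\psi$ are smooth, define
$$\Phi=\log\big(e^{\varphi_\delta}+e^{\psi}\big).$$
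Then $\varphi\le\Phi\le\log2$. The function $\log(e^x+e^y)$ is convex, so
$$\theta_\delta+dd^c\Phi\ \ge\ e^{\varphi_\delta-\Phi}(\theta_\delta+dd^c\varphi_\delta)+e^{\psi-\Phi}R\ \ge\ \tfrac12e^{\psi}R .$$
Since $\|f\|_\Phi\le\|f\|_\varphi$, Lemma \ref{boch} gives $f=\dbar v+w$ with
\begin{equation}\label{err}
\int_X|w|^2dV_\omega\le C,\qquad\int_Ue^{\psi}\lambda_q\,|w|^2dV_\omega\le C\delta .
\end{equation}

The functions $\lambda_n$ and $\psi$ are bounded in $L^1$, uniformly in $\delta$. For $\lambda_n$ this holds because $\int_XR\wedge\omega^{n-1}=\int_X\theta_\delta\wedge\omega^{n-1}$. For $\psi$ it follows from Green's formula, as $\sup\psi=0$ and $dd^c\psi\ge-C\omega$. So for $M>0$, the complement of
$$\Omega=\{x\in U:\ \psi(x)\ge-M,\ \lambda_n(x)\le M\}$$
has volume at most $C/M$. On $\Omega$, since $n-p\le q-1$,
$$\lambda_q^q\,M^{n-q}\ge\lambda_1\cdots\lambda_n\ge a\,\delta^{q-1}.$$
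By \eqref{err} it follows that $\int_\Omega|w|^2dV_\omega\le C_M\delta^{1/q}$. Applying Cauchy-Schwarz on $\Omega$ and on its complement, we get
$$\Big|\int_Xf\wedge u\Big|=\Big|\int_Xw\wedge u\Big|\le C\big(C_M\delta^{1/q}\big)^{1/2}+CM^{-1/2}.$$
Let $\delta\to0$, and then $M\to\infty$.
\end{proof}

\section{Kawamata-Viehweg vanishing in codimension one}

This section is independent of Section 3. For real $(1,1)$-classes, write $\alpha\cdot\xi=\int_X\alpha\wedge\xi\wedge\omega^{n-2}$. The Hodge index theorem says that this form has signature $(1,h^{1,1}-1)$. In particular,
\begin{equation}\label{hodge}
\alpha^2>0,\quad\alpha\cdot\xi=0,\quad\xi^2\ge0\qquad\Longrightarrow\qquad\xi=0 .
\end{equation}
We begin with the numerical consequences of the hypotheses. Part (c) is Ramanujam's connectedness lemma.

\begin{mylem}\label{num}
Under the hypotheses of Theorem B:

{\rm(a)} $L\cdot E\ge0$ for every effective $\R$-divisor $E$;

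{\rm(b)} $L^2>0$;

{\rm(c)} $A\cdot B>0$ whenever $D=A+B$ with $A$ and $B$ effective and non-zero.
\end{mylem}

\begin{proof}
(a) We may assume $E$ prime. The function $\chi$ of Lemma \ref{chi} is not identically $-\infty$ on $E$. So $\theta_\delta+dd^c\chi$ pulls back to a positive current on a desingularisation of $E$. This gives $\{\theta_\delta\}\cdot E\ge0$, and we let $\delta\to0$.

(b) Take $T\in\{\theta_\varepsilon\}$ as in Definition 1, with $p=2$. By \eqref{res} and (a),
$$\{\theta_\varepsilon\}^2=\int_Y\beta\wedge(\beta+[E])\wedge\mu^*\omega^{n-2}+\{\theta_\varepsilon\}\cdot\mu_*E\ \ge\ c .$$
Let $\varepsilon\to0$.

(c) Suppose $A\cdot B\le0$. By (a), $A^2\ge0$ and $B^2\ge0$, so $(A-tB)^2\ge0$ for all $t>0$. Choose $t>0$ with $(A-tB)\cdot\omega=0$. Then $\{A\}=t\{B\}$ by \eqref{hodge}. Hence $D^2=(1+t)^2t^{-1}A\cdot B\le0$, which contradicts (b).
\end{proof}

\begin{proof}[Proof of Theorem B]
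By Serre duality, we must show that $H^0(X,L^{-1})$ and $H^1(X,L^{-1})$ vanish. A non-zero section of $L^{-1}$, with divisor $E$, would give $L^2=-L\cdot E\le0$. This contradicts Lemma \ref{num}.

Now let $u$ be a smooth $\dbar$-closed $(0,1)$-form with values in $L^{-1}$. The bundle $P=\cO(D)\otimes L^{-1}$ has zero real Chern class, so it has a flat Hermitian metric. We compute in local flat unitary frames of $P$. Let $s$ be the canonical section of $\cO(D)$. Hodge theory gives
$$su=\eta+\dbar g,$$
where $g$ is a smooth section of $P$ and $\eta$ is harmonic. As $P$ is flat, the K\"ahler identities imply $d\eta=0$.

\medskip\noindent
\emph{Step 1: $\eta=0$.} The form $\xi=i\,\overline\eta\wedge\eta$ is globally defined, closed and semipositive, and $\xi\wedge\xi=0$. At points of $D$ we have $\eta=-\dbar g$, so there $\xi$ equals the $(1,1)$-part of the exact form $d(ig\overline\eta)$. Since the current $[D]$ is closed, $D\cdot\{\xi\}=0$. By \eqref{hodge}, $\{\xi\}=0$. Thus $\int_X\xi\wedge\omega^{n-1}=0$, and $\eta=0$.

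Locally $u=\dbar v$, and then $g_0=g-sv$ is holomorphic. The local sections $g_0$ agree modulo $s$, so they define a section $\sigma$ of $P$ on the possibly non-reduced divisor $D$. If $\sigma=0$, then $g/s$ is smooth and $u=\dbar(g/s)$. So it suffices to arrange that $\sigma=0$.

\medskip\noindent
\emph{Step 2: either $\sigma=0$, or $\sigma$ is flat and nowhere zero on $D_{\rm red}$.} Let $B\le D$ be the largest effective divisor on which $\sigma$ vanishes. Let $s_B$ be its canonical section, and put $A=D-B$. If $\sigma\ne0$, then $A\ne0$. The quotients $g_0/s_B$ define a section of $P\otimes\cO(-B)$ on $A$. By maximality of $B$, it vanishes identically on no component of $A_{\rm red}$. Hence $-B\cdot A\ge0$, and $B=0$ by Lemma \ref{num}(c).

So on each irreducible component of $D_{\rm red}$, the psh function $|\sigma|^2$ is a non-zero constant. Being holomorphic, $\sigma$ is then locally constant on $D_{\rm red}$ in flat frames.

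\medskip\noindent
\emph{Step 3: the map $H_1(D_{\rm red},\Z)\to H_1(X,\Z)$ is onto.} Otherwise its cokernel has a non-trivial finite quotient. This defines a connected finite \'etale cover $X'\to X$, of degree at least two, which is trivial over $D_{\rm red}$. Then $X'$ contains two disjoint copies $D_1,D_2$ of $D$. With respect to the pull-back of $\omega$, they satisfy $D_1^2=D_2^2=D^2>0$ and $D_1\cdot D_2=0$. This contradicts \eqref{hodge} on $X'$.

\medskip
To conclude, suppose $\sigma\ne0$. By Step 2, the monodromy $H_1(X,\Z)\to U(1)$ of $P$ is trivial on loops in $D_{\rm red}$. By Step 3, $P$ is the trivial flat bundle. Subtract a constant from $g$ so that $g$ vanishes at one point of $D$. This does not change $\dbar g$, and by Step 2 the new section $\sigma$ is zero.
\end{proof}

\section{Extension to higher codimension}

For Theorem C we need three more classical facts. Let $\kappa$ be a K\"ahler form on a compact $n$-fold $Y$, and put $V=\int_Y\kappa^n$ and $\kappa_\tau=\kappa+dd^c\tau$.
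\begin{enumerate}
\item[(i)] For every $\gamma>0$ and every smooth positive volume form $m$, there is a smooth $\tau$ with $\kappa_\tau>0$ and $\kappa_\tau^n=Ve^{\gamma\tau}m$ \cite{Aub78,Yau78}.
\item[(ii)] The energy $\cE(\tau)=\frac1{(n+1)V}\sum_{j=0}^n\int_Y\tau\,\kappa_\tau^j\wedge\kappa^{n-j}$ is concave on K\"ahler potentials, with differential $\kappa_\tau^n/V$ \cite{GZ17}.
\item[(iii)] There are $\gamma\in(0,1)$ and $C$ such that $\int_Xe^{-\gamma\rho}dV_\omega\le Ce^{-\gamma\sup\rho}$ for every quasi-psh $\rho$ with $\theta_1+dd^c\rho\ge0$ \cite{Tia87}.
\end{enumerate}
The idea is to put the norm of a representative of the dual class on the right-hand side of the Monge-Amp\`ere equation, and to improve the representative and the weight in turn. The use of the energy is modelled on the Ricci iteration \cite{Rub08}.

\begin{proof}[Proof of Theorem C]
Fix $\gamma$ as in (iii), and a small $\delta$ to be specified. Take $Y,\kappa,V,\psi$ from the proof of Lemma \ref{vol}. Take $\chi$ from Lemma \ref{chi}; its set of poles $W$ has dimension at most $n-p<q$. We identify $X$ and $Y$ over $U=X\setminus(Z\cup W)$. For a K\"ahler potential $\tau$ on $Y$, set
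$$\Phi_\tau=(1-\gamma)\chi+\gamma(\psi+\tau),\qquad\text{so that}\quad\theta_\delta+dd^c\Phi_\tau\ge\gamma\kappa_\tau\ \text{ on }U.$$

By \eqref{model}, $b\,\mu^*\{\omega\}-\{\kappa\}$ is psef for some $b$ independent of $\delta$. Hence $\int_Y\kappa^{n-q}\wedge\mu^*\omega^q\le b^{n-q}\int_X\omega^n$. Pointwise, $\lambda_q(\kappa_\tau)^{-q}\kappa_\tau^n\le\binom nq\kappa_\tau^{n-q}\wedge\omega^q$. H\"older's inequality now gives
\begin{equation}\label{inv}
\int_U\lambda_q(\kappa_\tau)^{-1}\,\frac{\kappa_\tau^n}V\le(C/V)^{1/q}\le C_1\delta^{1/q-1},
\end{equation}
with $C_1$ independent of $\delta$ and $\tau$. Choose $\delta$ so that $q\gamma^{-1}C_1\delta^{1/q}\le\frac14$.

Let $u_0$ be a smooth $\dbar$-closed $(0,n-q)$-form with values in $L^{-1}$. We construct smooth forms $u_k$ in its class, smooth positive volume forms $m_k$ on $Y$, and potentials $\tau_k$ such that
\begin{equation}\label{iter}
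m_k\ge|u_k|^2e^{\Phi_0}dV_\omega,\qquad\kappa_{\tau_k}^n=Ve^{\gamma\tau_k}m_k,\qquad\int_Ye^{\gamma\tau_k}m_{k+1}\le\tfrac12 .
\end{equation}
Start with any sufficiently large $m_0$. Given $u_k$ and $m_k$, fact (i) provides $\tau_k$. With $\Phi=\Phi_{\tau_k}$ we have $|u_k|^2e^\Phi dV_\omega\le\kappa_{\tau_k}^n/V$. If $f$ is a $\dbar$-closed $(n,q)$-form with $\|f\|_\Phi\le1$, then Lemma \ref{boch}, Cauchy-Schwarz and \eqref{inv} give
$$\Big|\int_Xf\wedge u_k\Big|^2=\Big|\int_Xw\wedge u_k\Big|^2\le\frac{q\delta}\gamma\int_U\lambda_q(\kappa_{\tau_k})^{-1}|u_k|^2e^\Phi dV_\omega\le\frac14 .$$
These $f$ form the unit ball of the annihilator of the smooth $\dbar$-exact forms in $L^2(e^\Phi)$. By Hahn-Banach, there is a smooth $u_{k+1}$ cohomologous to $u_k$ with $\int_X|u_{k+1}|^2e^\Phi dV_\omega<\frac12$. The measure $|u_{k+1}|^2e^{\Phi_0}dV_\omega$ has an upper semi-continuous density on $Y$. Approximating it from above gives $m_{k+1}$.

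By concavity of $\cE$, Jensen's inequality and \eqref{iter},
$$\cE(\tau_{k+1})-\cE(\tau_k)\ge\int_Y(\tau_{k+1}-\tau_k)\frac{\kappa_{\tau_{k+1}}^n}V\ge-\frac1\gamma\log\int_Ye^{\gamma\tau_k}m_{k+1}\ge\frac{\log2}\gamma .$$
By concavity again, $\int_Y\tau_k\kappa^n\ge V\cE(\tau_k)\to+\infty$. Since $\psi\circ\mu$ is integrable on $Y$, it follows that $\sup(\psi+\tau_k)\to+\infty$. The function $\psi+\tau_k$ extends to a $\theta_\delta$-psh function on $X$, so (iii) gives $\int_Xe^{-\gamma(\psi+\tau_k)}dV_\omega\to0$.

Since $\dim W<q$, the map $H^q(X,K_X\otimes L\otimes\cI_W^N)\to H^q(X,K_X\otimes L)$ is onto for every $N$. Taking $N$ large, we can represent any class in the target by a smooth form $f$ with $|f|^2e^{-(1-\gamma)\chi}$ bounded. As $\int_X|u_k|^2e^{\Phi_{\tau_k}}dV_\omega\le1$,
$$\Big|\int_Xf\wedge u_0\Big|^2=\Big|\int_Xf\wedge u_k\Big|^2\le\|f\|_{\Phi_{\tau_k}}^2\le C\int_Xe^{-\gamma(\psi+\tau_k)}dV_\omega\longrightarrow0 .$$
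Serre duality completes the proof.
\end{proof}

\end{document}
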